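\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Nop}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\mathbf w}

\title{Normalized skew $k$-Schur polynomials are Lorentzian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every graded skew $k$-Schur polynomial has a Lorentzian normalization, for every $k$ and every real value $q\ge0$ of the grading parameter.  The recent theorem of Nguyen-Dang and of Zhang on skew Schur polynomials is the case $q=0$, and also the case of large $k$.  We obtain the same conclusion for modified Hall--Littlewood polynomials, for $q$-Whittaker polynomials, and for all Demazure characters of affine type $A$.  These results come from a Hodge index theorem for products of $q$-twisted affine divided differences.  As an application, the numbers of subgroups of order $p^j$ in a finite abelian $p$-group form a log-concave sequence.
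\end{abstract}

\section{Introduction}

Huh, Matherne, M\'esz\'aros, and St.~Dizier \cite{HMMSD} found that Schur polynomials, once normalized, are Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}.  Their conjecture for skew shapes was settled independently by Zhang \cite[Theorem~1.1]{Zhang} and by Nguyen-Dang \cite[Theorem~1.1]{ND}, who also gave volume realizations and treated skew Schur $P$- and $Q$-functions.  Nguyen-Dang and Wang \cite[Theorem~1.1]{NDW} then settled the conjectures for key, Schubert, and Grothendieck polynomials.  All these families belong to finite root systems.  Here we extend the Lorentzian property of skew Schur and key polynomials to affine type $A$, where an additional real parameter appears.

The normalization of $f=\sum_\alpha c_\alpha x^\alpha\in\R[x_1,\ldots,x_n]$ is
\[
  \Nop(f)=\sum_\alpha c_\alpha\frac{x^\alpha}{\alpha_1!\cdots\alpha_n!}.
\]
Call a real symmetric bilinear form \emph{hyperbolic} if it has at most one positive eigenvalue.  By \cite[Theorem~2.30 and Proposition~2.33]{BH}, a homogeneous polynomial of degree $d$ with nonnegative coefficients is \emph{Lorentzian} exactly when each quadratic obtained from it by $d-2$ derivatives in nonnegative directions has a hyperbolic Hessian.  There is no further condition for $d\le1$, and we allow the zero polynomial.  The property is preserved by limits, by partial derivatives, and by setting a variable to zero.  If $\Nop(f)$ is Lorentzian, then $f$ has $M$-convex support and
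\begin{equation}\label{eq:logconcave}
  c_\alpha^2\ge c_{\alpha+\mathbf e_i-\mathbf e_j}\,c_{\alpha-\mathbf e_i+\mathbf e_j},
\end{equation}
where the $\mathbf e_i$ are the unit vectors \cite[Theorem~2.25 and Proposition~4.4]{BH}.

The $k$-Schur functions originate in work of Lapointe, Lascoux, and Morse \cite{LLM} on Macdonald positivity.  We follow the definition of Blasiak, Morse, Pun, and Summers \cite{BMPS}.  Let $\lambda=(\lambda_1,\ldots,\lambda_l)$ be a partition, and let $\psi_1\le\cdots\le\psi_l$ be integers with $\psi_i>i$.  The associated \emph{Catalan function} is
\begin{equation}\label{eq:catalan}
  H(\psi;\lambda)=\prod_{1\le i<j\le l}(1-R_{ij})
  \prod_{i=1}^l\ \prod_{\psi_i\le j\le l}(1-qR_{ij})^{-1}\,h_\lambda,
\end{equation}
where the raising operator $R_{ij}$ adds $\mathbf e_i-\mathbf e_j$ to the index of $h_\lambda=h_{\lambda_1}\cdots h_{\lambda_l}$.  If $\lambda$ is $k$-bounded, that is, $\lambda_1\le k$, then the choice $\psi_i=i+k+1-\lambda_i$ gives the \emph{$k$-Schur function} $s^{(k)}_\lambda$.  By \cite{BMPS}, it equals the spin generating function of the strong tableaux of Lam, Lapointe, Morse, and Shimozono \cite{LLMS}.  The \emph{skew $k$-Schur functions} are the coefficients in
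\begin{equation}\label{eq:skew}
  s^{(k)}_\lambda(x,x';q)=\sum_{\mu_1\le k}s^{(k)}_{\lambda/\mu}(x;q)\,s^{(k)}_\mu(x';q).
\end{equation}

\begin{theorem}\label{thm:main}
Let $k,n\ge1$, let $\lambda$ and $\mu$ be $k$-bounded partitions, and let $q\ge0$ be real.  Then $\Nop\bigl(s^{(k)}_{\lambda/\mu}(x_1,\ldots,x_n;q)\bigr)$ is Lorentzian.
\end{theorem}

We have $s^{(k)}_{\lambda/\mu}=s_{\lambda/\mu}$ if $q=0$ or $k\ge|\lambda|$, so Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{Zhang}.  The range of $q$ cannot be enlarged, since $s^{(1)}_{(1,1)}=s_{(1,1)}+qs_{(2)}$ has a negative coefficient for $q<0$.  We prove a stronger statement, Theorem~\ref{thm:catalan}, which is supersymmetric and also covers modified Hall--Littlewood and $q$-Whittaker polynomials.

Our second result concerns the affine Lie algebra $\widehat{\mathfrak{sl}}_n$, $n\ge2$, with simple roots $\alpha_0,\ldots,\alpha_{n-1}$.  For a dominant integral weight $\Lambda$ and an element $w$ of the affine Weyl group, let $V_w(\Lambda)$ be the Demazure module, and put
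\[
  \chi_{w,\Lambda}(x;q)=\sum_{\beta_0,\ldots,\beta_{n-1}\ge0}
  \dim V_w(\Lambda)_{\Lambda-\sum\beta_i\alpha_i}
  \Bigl(\frac{qx_1}{x_n}\Bigr)^{\beta_0}\prod_{i=1}^{n-1}\Bigl(\frac{x_{i+1}}{x_i}\Bigr)^{\beta_i}.
\]
For $w\in S_n$, this is a key polynomial divided by a monomial.

\begin{theorem}\label{thm:demazure}
For all $w$ and $\Lambda$ and every real $q\ge0$, the polynomial $\Nop\bigl(x^\kappa\chi_{w,\Lambda}(x;q)\bigr)$ is Lorentzian whenever $x^\kappa\chi_{w,\Lambda}$ is a polynomial.
\end{theorem}

The proofs in \cite{HMMSD,ND,NDW,Zhang} rest on the Hodge index theorem for projective varieties.  At $q=1$, Lam \cite{Lam} identified the $k$-Schur functions with Schubert classes of the affine Grassmannian, but we know of no variety that accounts for a general real $q$.  We therefore prove the required index theorem algebraically.  We use divided differences in variables $\xi_j$ subject to $\xi_{j+N}=q\xi_j$, and we multiply them by formal semi-infinite products such as $\prod_{j\le a}(z+\xi_j)$.  Theorem~\ref{thm:words} says that all coefficients of such a product of operators are dually Lorentzian, in the terminology of Ross, S\"u\ss, and Wannerer \cite{RSW}.

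Several ingredients have precedents.  The operators form a version of the nil Hecke ring of Kostant and Kumar \cite{KK}, and a deformation of the affine reflection representation of this kind appears in Elias \cite{Elias}.  Our calculus of classes imitates divisors on Bott--Samelson varieties, and Lemma~\ref{lem:transition} is an analogue of the Lascoux--Sch\"utzenberger transition formula.  Lemma~\ref{lem:glue} is a variant of the local-to-global arguments of Shenfeld and van Handel \cite{SvH}, Chan and Pak \cite{CP}, and Br\"and\'en and Leake \cite{BL}.  The cancellation along a well-chosen reduced word in Section~\ref{sec:demazure} is an affine counterpart of a device of Nguyen-Dang and Wang \cite{NDW}.

Section~\ref{sec:operators} sets up the operators and their positivity, and Section~\ref{sec:hodge} proves the index theorem.  Section~\ref{sec:catalan} deduces Theorem~\ref{thm:main} and the application to abelian groups.  Section~\ref{sec:demazure} proves Theorem~\ref{thm:demazure}.

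\section{Twisted affine divided differences}\label{sec:operators}

Fix $N\ge2$ and a real number $q>0$.  Let $W$ be the group of bijections $w$ of $\Z$ with $w(j+N)=w(j)+N$ and $\sum_{j=1}^N(w(j)-j)=0$.  For $a<b$ with $a\not\equiv b\pmod N$, the reflection $s_{ab}$ exchanges $a+rN$ and $b+rN$ for all $r\in\Z$.  The Coxeter generators $s_i=s_{i,i+1}$ depend only on $i$ modulo $N$, and $i$ is a right descent of $w$ exactly when $w(i)>w(i+1)$.  We refer to Bj\"orner and Brenti \cite{BB} for reduced words and Bruhat order.

Let $V$ be the real vector space with basis $\xi_1,\ldots,\xi_N,\omega_0,z_1,\ldots,z_n$.  Define $\xi_j$ and $\omega_a$ for all integers by
\[
  \xi_{j+N}=q\xi_j,\qquad \omega_a=\omega_{a-1}+\xi_a.
\]
A \emph{family} consists of a sign $\pm$, linear forms $\eta_j=\zeta\pm\xi_j$ with $\zeta\in\{0,z_1,\ldots,z_n\}$ fixed, and an invertible symbol $T_0$.  It determines elements $T_a$, $a\in\Z$, through
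\[
  T_a=\eta_a^{\pm1}T_{a-1}.
\]
Given finitely many families, let $\mathcal A$ be the ring obtained from $\Sym V$ by inverting all $\eta_j$ and adjoining all $T_0^{\pm1}$.  The group $W$ acts on $\mathcal A$ by $w\xi_j=\xi_{w(j)}$, $wz_i=z_i$, and
\[
  w\omega_a=\omega_a+\sum_{j\in w\Z_{\le a}\setminus\Z_{\le a}}\xi_j
  -\sum_{j\in\Z_{\le a}\setminus w\Z_{\le a}}\xi_j,
\]
with the multiplicative version of this rule for $T_a$.  Thus $\omega_a$ and $T_a$ behave like $\sum_{j\le a}\xi_j$ and $\prod_{j\le a}\eta_j^{\pm1}$.  Both are fixed by $s_i$ unless $i\equiv a\pmod N$.

We work in one of two settings.  Each comes with a homomorphism $\eps\colon\mathcal A\to\R[z_1^{\pm1},\ldots,z_n^{\pm1}]$ satisfying $\eps(z_i)=z_i$, $\eps(\omega_0)=0$, and $\eps(T_0)=1$.
\begin{enumerate}
\item[(A)] Every $\zeta$ is one of the variables $z_i$, and $\eps(\xi_j)=0$.
\item[(B)] There is one family, with $\eta_j=\xi_j$.  Moreover, $n=N$ and $\eps(\xi_j)=z_j$ for $1\le j\le N$.
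\end{enumerate}
In both settings, each $\eps(\eta_j)$ is a positive multiple of a variable.

In the skew group ring of $W$ over the fraction field of $\mathcal A$, put $\partial_i=(\xi_i-\xi_{i+1})^{-1}(1-s_i)$.  We write $\partial_i(f)\in\mathcal A$ for the result of applying $\partial_i$ to $f\in\mathcal A$, so that
\begin{equation}\label{eq:leibniz}
  \partial_if=(s_if)\partial_i+\partial_i(f).
\end{equation}
We have $\partial_{i+N}=q^{-1}\partial_i$ and $\partial_i^2=0$.  Moreover, $\partial_i$ and $\partial_j$ commute when $s_i$ and $s_j$ do, and $\partial_i\partial_{i+1}\partial_i=\partial_{i+1}\partial_i\partial_{i+1}$ when $N\ge3$.  Define $\partial_w$ by choosing one reduced word for each $w\in W$.  The product along any other reduced word is a positive multiple of $\partial_w$, and the product along a nonreduced word is zero.  The $\partial_w$ are linearly independent over $\mathcal A$, by triangularity.

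An \emph{operator word} is an expression
\[
  \bw=\tau_0\,\partial_{i_1}\tau_1\,\partial_{i_2}\cdots\partial_{i_m}\tau_m,
\]
where each $\tau_j$ is a product, possibly empty, of elements $T_a$ from the given families.  We call $i_1,\ldots,i_m$ its \emph{letters}, and the place occupied by $\tau_j$ its \emph{slot} $j$.  Expand $\bw=\sum_{u\in W}c_u\partial_u$ with $c_u\in\mathcal A$, and put $P_{\bw,u}=\eps(c_u)$.  This is a homogeneous Laurent polynomial in $z$.  Changing a letter by a multiple of $N$ only rescales it by a positive constant, and we do so freely.

\begin{theorem}\label{thm:words}
Let $\bw$ be an operator word, $u\in W$, and $\kappa\in\Z^n$.  If $z^\kappa P_{\bw,u}(z^{-1})$ is a polynomial, then its normalization is Lorentzian.
\end{theorem}

The proof requires more directions than the variables $z_i$.  Fix $\bw$ and $u$, and put $E=V^{m+1}$, with one summand for each slot.  Elements of $E$ are called \emph{classes}, and $f^{(j)}$ denotes $f\in V$ placed in slot $j$.  Define a linear map
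\[
  I\colon\Sym E\longrightarrow\R[z_1^{\pm1},\ldots,z_n^{\pm1}]
\]
on a product of classes $f^{(j)}$ as follows: insert each $f$ into slot $j$ of $\bw$, take the coefficient of $\partial_u$, and apply $\eps$.  In particular, $I(1)=P_{\bw,u}$.  A class $v$ is \emph{null} if $I(v\Sym E)=0$, and $v\sim v'$ means that $v-v'$ is null.  A linear form $g$ in $z$ is identified with the class $g^{(0)}$.  Then $I(gb)=gI(b)$ for all $b$, and $f^{(0)}\sim\eps(f)$.

For $1\le j\le m$, put $D_j=\xi_{i_j}^{(j)}-\xi_{i_j+1}^{(j-1)}$.  Let $\bw_j$ be the word obtained by deleting $\partial_{i_j}$, and let $I_j$ be its map.  Since $\partial_i\xi_i-\xi_{i+1}\partial_i=1$,
\begin{equation}\label{eq:delete}
  I(D_jb)=I_j(b),
\end{equation}
where classes are carried to $\bw_j$ by adding their entries in slots $j-1$ and $j$.  By \eqref{eq:leibniz},
\begin{equation}\label{eq:step}
  f^{(j)}\sim(s_{i_j}f)^{(j-1)}+\partial_{i_j}(f)D_j\qquad(f\in V).
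\end{equation}
We say that $\bw$ \emph{contains} $u$ if a subsequence of its letters is a reduced word for $u$.  If it does not, then $I=0$.  Call $j$ \emph{relevant} if $\bw_j$ contains $u$.  For all other $j$, the class $D_j$ is null.

Define linear functionals on $V$ by $\partial_{ab}(f)=(f-s_{ab}f)/(\xi_a-\xi_b)$.  Then
\begin{equation}\label{eq:coroot}
  \partial_{ab}(\xi_{a+rN})=q^r,\qquad
  \partial_{ab}(\xi_{b+rN})=-q^r,\qquad
  \partial_{ab}(\omega_c)=\sum_{r:\ a+rN\le c<b+rN}q^r,
\end{equation}
and $\partial_{ab}$ vanishes on the other $\xi_j$.  Call $f\in V$ \emph{dominant} if $\partial_i(f)\ge0$ for all $i$.  The element $f-\sum_{c=0}^{N-1}\partial_c(f)\omega_c$ is $W$-invariant.  Hence $\partial_{ab}(f)\ge0$ for dominant $f$, with strict inequality if all $\partial_i(f)>0$.

Suppose that $i_1,\ldots,i_p$ is a reduced word for $w$.  Iterating \eqref{eq:step} gives the Chevalley formula
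\begin{equation}\label{eq:chevalley}
  f^{(p)}\sim\eps(wf)+\sum_{j=1}^p\partial_{a_jb_j}(f)D_j,
\end{equation}
where $(a_j,b_j)$ is the image of $(i_j,i_j+1)$ under $s_{i_p}\cdots s_{i_{j+1}}$.  This pair is an inversion of $w$, meaning that $a_j<b_j$ and $w(a_j)>w(b_j)$.  Deleting the letter $i_j$ leaves a word for $ws_{a_jb_j}$.

\begin{lemma}\label{lem:transition}
Suppose that $i_1,\ldots,i_p$ is a reduced word for $w$, and that $c$ is the only right descent of $w$ modulo $N$.  Put $\eta=\eta_{c+1}$ for a family of sign $+$, and $\eta=\eta_c$ for a family of sign $-$.  Then $\eta T_c=T_{c\pm1}$, and
\[
  \eps(w\eta)\sim\eta^{(p)}+\sum_{j=1}^pc_jD_j\qquad\text{with all }c_j\ge0.
\]
\end{lemma}

\begin{proof}
The permutation $w$ is increasing on $[c+1,c+N]$ and on its translates by multiples of $N$.  It therefore has no inversion of the form $(c+1,b)$ or $(a,c)$.  By \eqref{eq:coroot} and periodicity, every inversion $(a,b)$ satisfies $\partial_{ab}(\xi_{c+1})\le0$ and $\partial_{ab}(\xi_c)\ge0$.  Thus $\partial_{ab}(\eta)\le0$, and \eqref{eq:chevalley} applies.
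\end{proof}

Fix an upper bound $L$ for the number of letters in the words considered.  Let $V_+$ be the polyhedral cone of dominant $f\in V$ such that $\eps(wf)$ has nonnegative coefficients whenever $\ell(w)\le L$.  It contains every $z_i$.  Its interior consists of the points at which all these inequalities are strict, and it contains $\omega_0+\cdots+\omega_{N-1}+C(z_1+\cdots+z_n)$ for large $C$.  Put $K=V_+^{m+1}\subset E$.  Inequalities between Laurent polynomials are meant coefficientwise.

\begin{lemma}\label{lem:positive}
Let $a_1,\ldots,a_r\in K$.
\begin{enumerate}
\item[\rm(a)] We have $I(a_1\cdots a_r)\ge0$.
\item[\rm(b)] Let $\theta\in\Sym E$ satisfy $I(\theta b)\ge0$ for all products $b$ of elements of $K$.  For each $i$, suppose that $a_i$ lies in the relative interior of $K\cap F_i$, where $F_i$ is a sum of slots of $E$.  If $I(\theta v_1\cdots v_r)\ne0$ for some $v_i\in F_i$, then $I(\theta a_1\cdots a_r)\ne0$.
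\item[\rm(c)] If $\bw$ contains $u$, all $a_i$ are interior to $K$, and $r\ge m-\ell(u)$, then $I(a_1\cdots a_r)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply $\eps$ coefficientwise to expansions in the $\partial_v$.  Reading the word from left to right, it suffices to prove $\eps(\partial_wg)\ge0$ when $\ell(w)\le L$ and either $g\in V_+$ or $g=T_c$.  The first case is \eqref{eq:chevalley}.  For the second, use induction on $\ell(w)$, starting from the fact that $\eps(T_c)$ is a positive multiple of a monomial.  If $w$ has a right descent $i\not\equiv c$, then $\partial_wT_c$ is a positive multiple of $\partial_{ws_i}T_c\partial_i$, and we are done.  Otherwise, Lemma~\ref{lem:transition} expresses $\eps(w\eta)\,\eps(\partial_wT_c)$ as $\eps(\partial_wT_{c\pm1})$ plus a nonnegative combination of terms $\eps(\partial_vT_c)$ with $\ell(v)<\ell(w)$.  The first term falls under the case just treated.

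(b) Suppose that $I(\theta a_1\cdots a_r)=0$.  For $v\in K\cap F_1$, we have $a_1-\delta v\in K$ for small $\delta>0$.  Hence $I(\theta va_2\cdots a_r)=0$.  Repeat this in each factor, and use that $K\cap F_i$ spans $F_i$.

(c) Let $J$ be the set of positions outside a reduced subword for $u$.  By \eqref{eq:delete}, $I(z_1^{r-|J|}\prod_{j\in J}D_j)$ is a positive multiple of a monomial.  Now apply (b) with $\theta=1$.
\end{proof}

\section{A Hodge index theorem for operator words}\label{sec:hodge}

A linear functional on Laurent polynomials is \emph{admissible} if it has the form $\Phi(f)=[z^\gamma](gf)$, where $\gamma\in\Z^n$ and $g$ is a product of linear forms in $z$ with nonnegative coefficients.

\begin{proposition}\label{prop:hodge}
For every operator word, every $u\in W$, every admissible $\Phi$, and every list $a_1,\ldots,a_r\in K$, the form
\begin{equation}\label{eq:form}
  (v,v')\longmapsto\Phi I(a_1\cdots a_rvv')
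\end{equation}
on $E$ is hyperbolic.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:words}, assuming Proposition~\ref{prop:hodge}]
The polynomial $f=\Nop(z^\kappa P_{\bw,u}(z^{-1}))$ has nonnegative coefficients by Lemma~\ref{lem:positive}.  Let $d$ be its degree, and identify directions with linear forms in $z$.  The derivative of $f$ in the directions $a_1,\ldots,a_d$ equals $[z^\kappa]I(a_1\cdots a_d)$.  So the required Hessians are restrictions of forms \eqref{eq:form}.
\end{proof}

A form is hyperbolic if and only if it is negative semidefinite on a subspace of codimension at most one.  A hyperbolic form is negative semidefinite on the orthogonal complement of any vector of positive square.  The next lemma gives a criterion for a sum of such forms to be hyperbolic.

\begin{lemma}\label{lem:glue}
Let $C$ be a symmetric trilinear form on a real vector space, let $A,E_0,\ldots,E_s$ be vectors, and put $H=\sum_jE_j$.  Assume the following.
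\begin{enumerate}
\item[\rm(i)] For each $j$, the equality $C(E_j,A,v)=0$ implies $C(E_j,v,v)\le0$.
\item[\rm(ii)] For $i\ne j$, both $C(E_i,E_j,H)$ and $C(E_i,E_j,A)$ are nonnegative.
\item[\rm(iii)] The graph in which $i\ne j$ are adjacent when $C(E_i,E_j,A)>0$ is connected.
\end{enumerate}
Then $C(H,\cdot,\cdot)$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $C(H,A,v)=0$.  For real numbers $t_0,\ldots,t_s$, put $v_j=v+\sum_i(t_i-t_j)E_i$.  The equations $C(E_j,A,v_j)=0$ read
\[
  \sum_{i\ne j}C(E_i,E_j,A)(t_j-t_i)=C(E_j,A,v).
\]
The left side is the Laplacian of a connected weighted graph, and the right sides sum to zero.  Hence there is a solution.  Expanding $v_j=(v+\sum_it_iE_i)-t_jH$ gives
\[
  \sum_jC(E_j,v_j,v_j)=C(H,v,v)+\sum_{i<j}(t_i-t_j)^2\,C(E_i,E_j,H).
\]
By (i) and (ii), $C(H,v,v)\le0$.
\end{proof}

We treat one base case separately.  It plays the role of a Richardson surface.

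\begin{lemma}\label{lem:surface}
Suppose that all $\tau_j=1$, that the letters form a reduced word for $w$, and that $u<w$ with $\ell(w)=\ell(u)+2$.  Then the real form $B(v,v')=I(vv')$ is hyperbolic.
\end{lemma}

\begin{proof}
For degree reasons, $B$ takes real values and has the linear forms in $z$ in its kernel.  By \eqref{eq:chevalley}, the relevant $D_j$ span $E$ modulo the kernel.  Exactly two elements $w_1,w_2$ lie strictly between $u$ and $w$ in Bruhat order, so $\bw_j$ is reduced for exactly two relevant $j$.  Let $J$ be the set of the other relevant positions, and let $X$ be the span of the $D_j$ with $j\in J$.  Let $Y\cong V$ be the last slot of $E$.  Since nonreduced products vanish, $B(X,Y)=0$.

Apply \eqref{eq:chevalley} to $f=\omega_0+\cdots+\omega_{N-1}$.  We get numbers $c_i>0$ with $\sum_ic_iB(D_i,D_j)=0$ for $j\in J$.  The symmetric matrix $(c_ic_jB(D_i,D_j))_{i,j\in J}$ thus has nonnegative off-diagonal entries and nonpositive row sums.  So $B$ is negative semidefinite on $X$.

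Two applications of \eqref{eq:chevalley} show that
\[
  B(f,f')=\alpha_1(f)\beta_1(f')+\alpha_2(f)\beta_2(f')\qquad(f,f'\in Y),
\]
where $\alpha_i$ and $\beta_i$ are positive multiples of the functionals $\partial_{ab}$ belonging to the reflections $w^{-1}w_i$ and $w_i^{-1}u$.  Distinct reflections have nonproportional functionals.  Indeed, suppose that $\partial_{ab}$ and $\partial_{a'b'}$ are proportional.  The ratio is positive, so \eqref{eq:coroot} gives $a\equiv a'\pmod N$.  After a translation we have $a=a'$ and the ratio is $1$.  Then $b=b'$, because $\partial_{ab}(\omega_0+\cdots+\omega_{N-1})$ increases strictly with $b$.

It follows that $B|_Y$ has rank two for every $q>0$.  Its matrix is continuous in $q$, so its signature does not depend on $q$.  For $q=1$, the element $\xi_1^2+\cdots+\xi_N^2$ is $W$-invariant, and therefore $\sum_jB(\xi_j,\xi_j)=0$ on $Y$.  If $B|_Y$ were positive semidefinite, every $\xi_j$ would lie in its kernel, which is $\ker\alpha_1\cap\ker\alpha_2$.  This contradicts \eqref{eq:coroot}.  Hence $B|_Y$ is hyperbolic for all $q>0$.

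Finally, choose a plane $Y_0\subseteq Y$ on which $B$ is nondegenerate.  Modulo the kernel of $B$, the subspace $X$ has codimension at most two and is orthogonal to $Y_0$.  The quotient is therefore the orthogonal sum of the images of $X$ and $Y_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hodge}]
Define the \emph{depth} of $\bw$ as the sum, over all its factors $T_a$, of the index of the slot containing the factor.  We use induction on $m$ and, for fixed $m$, on the depth.  We may assume that $\bw$ contains $u$.

Three reductions will be used.  First, appending $z_i$ to the list and replacing $\Phi$ by $\Phi(z_i^{-1}\,\cdot\,)$ leaves \eqref{eq:form} unchanged.  Second, hyperbolicity is a closed condition, so we may perturb the $a_i$ within $K$.  Third, once $r$ is fixed, we may assume that $\Phi$ is positive on all monomials occurring in $I(\Sym^{r+2}E)$.  To see this, note that these monomials are finite in number and have the same degree.  The form is zero unless this degree is $\sum_i\gamma_i-\deg g$.  In the remaining case, write $\Phi(f)=[z^{\gamma+(M,\ldots,M)}]\bigl((z_1\cdots z_n)^Mgf\bigr)$ with $M$ large.  Then add $\delta(z_1+\cdots+z_n)$ to each linear factor of $(z_1\cdots z_n)^Mg$, and let $\delta\downarrow0$.

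We shall apply Lemma~\ref{lem:glue} three times, always in the following way.  One entry $H$ of the list is written as
\begin{equation}\label{eq:decomposition}
  H\sim E_0+\sum_jc_jD_j,\qquad c_j\ge0,
\end{equation}
where either $E_0\in K$ or $I(E_0\,\cdot\,)$ is the map of another operator word with the same letters.  Let $b$ be the product of the other entries, let $A$ be interior to $K$, and put $C(v,v',v'')=\Phi I(bvv'v'')$, with $\Phi$ positive as above.  The summands are $E_0$ and those $c_jD_j$ for which $j$ is relevant and $c_j>0$.  Condition (ii) follows from \eqref{eq:delete} and Lemma~\ref{lem:positive}(a).  By Lemma~\ref{lem:positive}(b), the bilinear form of each summand is either zero or positive at $(A,A)$.  So (i) holds for a summand as soon as its form is hyperbolic.  For $D_j$, this is given by \eqref{eq:delete} and induction on $m$.  Each time, it remains to check that $C(E_0,\cdot,\cdot)$ is hyperbolic and that (iii) holds.

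\medskip\noindent\emph{Step 1: clearing a block.}
A \emph{block} is a factor of $\bw$, occupying the letters in positions $p,\ldots,p'$, of one of the forms
\[
  \partial_i\partial_i,\qquad
  \partial_i\partial_j\quad(s_i\ne s_j\text{ commuting}),\qquad
  \partial_i\partial_j\partial_i\quad(j=i\pm1,\ N\ge3),
\]
such that $i_1,\ldots,i_{p'-1}$ is reduced.  Its inner slots $p,\ldots,p'-1$ contain no factor $T_a$.  Let $E'$ be the sum of the other slots, and put $K'=K\cap E'$.  We claim that the proposition holds for $\bw$ if it holds for all lists in $K'$.

By \eqref{eq:step}, the space $E$ is spanned by $E'$, the null classes, and $D_p,\ldots,D_{p'-1}$.  For blocks of the second and third kinds, \eqref{eq:step} also gives, respectively,
\begin{equation}\label{eq:block}
  \omega_i^{(p+1)}\sim(s_i\omega_i)^{(p-1)}+D_p,\qquad
  \omega_j^{(p+2)}\sim(s_is_j\omega_j)^{(p-1)}+D_p+D_{p+1}.
\end{equation}
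Thus in all cases $E$ is spanned by $E'$, the null classes, and $y=\xi_i^{(p)}$.  Symmetric polynomials in $\xi_i,\xi_{i+1}$ commute with $\partial_i$, so $I$ vanishes on all multiples of $(y-\xi_i^{(p-1)})(y-\xi_{i+1}^{(p-1)})$.  Inside $I$, every product of classes can therefore be replaced by a combination of products with at most one factor outside $E'$.

We prove the claim by induction on the number of entries outside $K'$.  Append $m$ copies of $z_1$.  Perturb the entries in $K'$ into the relative interior of $K'$, and the others into the interior of $K$.  Let $H$ be one of the latter.  Applying \eqref{eq:chevalley} to its components in the inner slots gives \eqref{eq:decomposition}, with $E_0$ in the relative interior of $K'$.  The form $C(E_0,\cdot,\cdot)$ is hyperbolic by the present induction.  If $h$ is relevant, Lemma~\ref{lem:positive}(c) gives classes with $I(D_hv_1\cdots v_{r+1})\ne0$, and we may take all but one of them in $E'$.  Lemma~\ref{lem:positive}(b) then gives $I(D_hE_0bA)\ne0$.  So $E_0$ is adjacent to every other summand, and the claim follows.

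\medskip\noindent\emph{Step 2: braid moves.}
Consider a block and a list in $K'$, with product $a$.  For a block $\partial_i\partial_i$, the form \eqref{eq:form} vanishes on the span of $E'$ and the null classes.  This span has codimension at most one.  By Step 1, the proposition holds for $\bw$.

For the other two kinds, let $\bw'$ be obtained by replacing the block with $\partial_j\partial_i$ or $\partial_j\partial_i\partial_j$.  We show that the proposition for $\bw'$ implies it for $\bw$.  The two maps $I$ agree on $\Sym E'$, so \eqref{eq:form} is hyperbolic on $E'$.  For a commuting block, this suffices by \eqref{eq:block}.  For a block $\partial_i\partial_j\partial_i$, we must add the class $D=D_{p+1}$.  It is orthogonal to $E'$, because $\partial_i^2=0$.  Moreover,
\[
  \partial_i(\xi_j-\xi_{j+1})\partial_i=-\partial_i.
\]
So $I(aD^2)\le0$, by Lemma~\ref{lem:positive}(a) for the word in which the block is replaced by $\partial_i$.  Hence \eqref{eq:form} is hyperbolic on $E$, and Step 1 completes the implication.  These moves change neither $m$ nor the depth.

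Let $p\ge1$ be the first slot with $\tau_p\ne1$, and put $p=m$ if there is none.  Any two reduced words for an element are connected by such moves.  If $i_1,\ldots,i_p$ is not reduced, moves within its longest reduced initial segment produce a block $\partial_i\partial_i$, and we are done.  We may thus assume that $i_1,\ldots,i_p$ is a reduced word for some $w$, and we may replace it by any other.

\medskip\noindent\emph{Step 3: lowering the depth.}
Suppose that $p\ge1$ and that $\tau_p$ has a factor $T_c$.  If $w$ has a right descent $i\not\equiv c\pmod N$, arrange that $i_p=i$.  Then $T_c$ can be moved to slot $p-1$ without changing $I$, and induction on the depth applies.

Otherwise, Lemma~\ref{lem:transition} applies.  Append $m$ copies of $z_1$, and perturb all entries into the interior of $K$.  Then append $H=\eps(w\eta)$, which is a positive multiple of a variable.  The lemma gives \eqref{eq:decomposition} with $E_0=\eta^{(p)}$.  Multiplication by $E_0$ replaces $T_c$ with $T_{c\pm1}$, which commutes with $\partial_{i_p}$ and can be moved to slot $p-1$.  So $C(E_0,\cdot,\cdot)$ is hyperbolic by induction on the depth.  By Lemma~\ref{lem:positive}(c), $E_0$ is adjacent to every other summand.

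\medskip\noindent\emph{Step 4: depth zero.}
Now the letters form a reduced word.  We absorb the monomial $\eps(\tau_0)$ into $\Phi$, so that all $\tau_j=1$.  Put $d=m-\ell(u)$.  The map $I$ sends a product of $s$ classes to a polynomial of degree $s-d$, and hence to zero if $s<d$.  We may assume that $r+2\ge d$, and we use induction on $r$.

Let $r=0$.  By \eqref{eq:chevalley}, the linear forms in $z$ and the relevant $D_j$ span $E$ modulo null classes.  If $d=0$, no $j$ is relevant.  On linear forms in $z$, the form is then zero or a positive multiple of the Hessian of a derivative of $z^\gamma$ in nonnegative directions.  It is hyperbolic because monomials are Lorentzian.  If $d=1$, exactly one $j$ is relevant, and the form vanishes on the space of linear forms in $z$.  So it is hyperbolic.  The case $d=2$ is Lemma~\ref{lem:surface}.

Let $r\ge1$.  Perturb all entries into the interior of $K$, and take $H=a_r$.  Formula \eqref{eq:chevalley} gives \eqref{eq:decomposition}, where all $c_j>0$ and $E_0$ is a linear form in $z$ with positive coefficients.  Since $\Phi(E_0\,\cdot\,)$ is admissible, $C(E_0,\cdot,\cdot)$ is hyperbolic by induction on $r$.  If $r+2>d$, then $E_0$ is adjacent to every other summand by Lemma~\ref{lem:positive}(c).

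If $r+2=d$, then $C(E_0,\cdot,\cdot)=0$, and we discard $E_0$.  By Lemma~\ref{lem:positive}(c), two relevant positions are adjacent when the word obtained by deleting both still contains $u$.  The graph in (iii) is thus the $1$-skeleton of the subword complex, whose facets are the complements of the reduced subwords for $u$.  Knutson and Miller \cite[Theorem~3.7]{KM} proved that every nonempty subword complex in a Coxeter group is a ball or a sphere.  Its dimension here is $d-1\ge2$, so the graph is connected.
\end{proof}

\section{Catalan functions and the main theorem}\label{sec:catalan}

We now express Catalan functions by operator words.  We use plethystic notation, and write $\sigma[Y]=\sum_{r\ge0}h_r[Y]$.  For $q>0$ with $q\ne1$, define alphabets $X_a$ by their power sums
\[
  p_r[X_a]=\frac{\xi_{a-N+1}^r+\cdots+\xi_a^r}{1-q^{-r}}.
\]
Then $X_a=X_{a-1}+\xi_a$ and $X_{a+N}=qX_a$.  Every symmetric function of $X_a$ is fixed by $s_i$ for $i\not\equiv a\pmod N$.

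\begin{lemma}\label{lem:raising}
Let $\psi_1\le\cdots\le\psi_l$ satisfy $i<\psi_i\le i+N$.  Put $\gamma_i=N+i-\psi_i$, and let $C_i=\partial_{\gamma_i-i}\cdots\partial_{2-i}\partial_{1-i}$, a product of $\gamma_i$ factors.  Let $g_1,\ldots,g_l$ be symmetric functions.  Applying $C_l\,g_l[X_{1-l}]\cdots C_1\,g_1[X_0]$ to $1$ and setting $\xi=0$ gives
\[
  [t^\gamma]\ \prod_{i<j}\Bigl(1-\frac{t_j}{t_i}\Bigr)
  \prod_{i=1}^l\ \prod_{\psi_i\le j\le l}\Bigl(1-\frac{qt_j}{t_i}\Bigr)^{-1}
  \prod_{i=1}^lg_i(t_i,\ldots,t_l).
\]
\end{lemma}

\begin{proof}
Put $a=1-i$.  Since $\gamma_i<N$, the operator $C_i$ acts on polynomials in $\xi_a,\ldots,\xi_{a+\gamma_i}$ by ordinary divided differences.  As $X_{a+\gamma_i}=qX_{1-\psi_i}$, we get
\begin{equation}\label{eq:residue}
  C_i(\xi_a^r)=h_{r-\gamma_i}(\xi_a,\ldots,\xi_{a+\gamma_i})
  =[t_i^{\gamma_i}]\ t_i^r\,\sigma\bigl[(qX_{1-\psi_i}-X_{-i})/t_i\bigr].
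\end{equation}
The letters of $C_i$ lie in $[1-i,N-\psi_i]$.  Hence $C_i$ commutes with the symmetric functions of $X_{1-j}$ for $i<j\le\psi_i$.

Put $U^i_j=t_j+\cdots+t_i+X_{-i}$ for $j\le i$, and $U^i_j=X_{1-j}$ for $j>i$.  We claim that the polynomial obtained after applying $C_i$ is
\[
  [t_1^{\gamma_1}\cdots t_i^{\gamma_i}]\ \prod_{h=1}^ig_h[U^i_h]\;
  \sigma\bigl[(qU^i_{\psi_h}-U^i_{h+1})/t_h\bigr].
\]
Assume this for $i-1$, and multiply by $g_i[X_{1-i}]$.  The result depends on $\xi$ only through $X_{1-i}=X_{-i}+\xi_a$ and the $X_{1-j}$ with $i<j\le\psi_i$.  So it is a polynomial in $\xi_a$ whose coefficients commute with $C_i$.  Formula \eqref{eq:residue} replaces $\xi_a$ by $t_i$, which turns $U^{i-1}_j$ into $U^i_j$, and it supplies the new factor $\sigma$.  This proves the claim.  Taking $i=l$ and $\xi=0$ proves the lemma.
\end{proof}

For finite sets of variables $x$ and $y$, let $g\mapsto g(x|y)$ be the specialization of symmetric functions given by
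\[
  \sum_{r\ge0}h_r(x|y)t^r=\prod_j(1+y_jt)\prod_i(1-x_it)^{-1}.
\]
Let $s_\mu^\perp$ be the adjoint of multiplication by $s_\mu$.

\begin{theorem}\label{thm:catalan}
Let $H=H(\psi;\lambda)$, and suppose that the numbers $f_i=\lambda_i+\psi_i-i$ satisfy $k+1\ge f_1\ge\cdots\ge f_l$.  Then there is a unique expansion
\begin{equation}\label{eq:coproduct}
  H(x,x')=\sum_{\mu_1\le k}H_\mu(x)\,s^{(k)}_\mu(x'),
\end{equation}
and $\Nop(H_\mu(x|y))$ is Lorentzian for every real $q\ge0$.  Moreover, $\Nop\bigl((s_\mu^\perp H)(x|y)\bigr)$ is Lorentzian for every partition $\mu$ and every real $q\ge0$.
\end{theorem}

\begin{proof}
First let $q>0$ and $q\ne1$.  Work in setting (A) with $N=k+1$, and give each family its own variable $z$.  Map $\mathcal A$ to the ring of power series in $\xi$ over $\R[z_1^{\pm1},\ldots,z_n^{\pm1}]$ by $\omega_a\mapsto p_1[X_a]$ and
\begin{equation}\label{eq:series}
  T_a\longmapsto\sum_{r\ge0}e_r[X_a]z^{a-r}\quad(\text{sign }+),\qquad
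  T_a\longmapsto\sum_{r\ge0}h_r[X_a]z^{-a-r}\quad(\text{sign }-).
\end{equation}
These rules respect $T_a=(z\pm\xi_a)^{\pm1}T_{a-1}$ and the action of $W$.  The map $\eps$ becomes evaluation at $\xi=0$.  Take one family of sign $-$ with $z=x_i^{-1}$ for each $x_i$, and one of sign $+$ with $z=y_j^{-1}$ for each $y_j$.  The product of their elements $T_0$ becomes
\[
  \Omega(x|y)=\sum_\nu s_\nu(x|y)\,s_\nu[X_0].
\]

Put $f_0=N$ and $g_i=e_{l-i+1}^{\,f_{i-1}-f_i}$, and let $\mathbf H$ be the operator of Lemma~\ref{lem:raising}.  Then $\prod_ig_i(t_i,\ldots,t_l)=\prod_it_i^{N-f_i}=t^{\gamma-\lambda}$.  Apply the lemma with $g_1s_\nu$ in place of $g_1$, and sum over $\nu$.  The resulting coefficient extraction is \eqref{eq:catalan}, with $t_j/t_i$ in the role of $R_{ij}$.  Thus
\begin{equation}\label{eq:realization}
  \mathbf H\bigl(\Omega(x|y)\bigr)\big|_{\xi=0}=H(x|y).
\end{equation}

For a $k$-bounded partition $\mu$ with $r$ parts, put
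\[
  w_\mu=(s_{\mu_r-r}\cdots s_{1-r})\cdots(s_{\mu_1-1}\cdots s_0).
\]
By Lapointe and Morse \cite{LM}, this word is reduced, and $\mu\mapsto w_\mu$ is a bijection onto the elements of $W$ with no right descent other than $0$ modulo $N$.  Use this word to define $\partial_{w_\mu}$.  The operator attached above to $s^{(k)}_\mu$ has $\gamma=\mu$ and all $g_i=1$, so it is $\partial_{w_\mu}$.  Writing $\Omega(x')=\Omega(x'|\varnothing)$, we get $\partial_{w_\mu}(\Omega(x'))|_{\xi=0}=s^{(k)}_\mu(x')$.  All other $\partial_u$ annihilate $\Omega(x')$.

Expand the operator $\mathbf H\,\Omega(x|y)=\sum_uc_u\partial_u$, apply it to $\Omega(x')$, and set $\xi=0$.  Since $\Omega(x|y)\Omega(x')=\Omega(x,x'|y)$, equation \eqref{eq:realization} yields \eqref{eq:coproduct} with
\[
  H_\mu(x|y)=c_{w_\mu}\big|_{\xi=0}.
\]
Now replace each factor $e_{l-i+1}[X_{1-i}]$ of $\mathbf H$ by the element $T_{1-i}$ of a new family of sign $+$.  This turns $\mathbf H\,\Omega(x|y)$ into an operator word $\bw$.  By \eqref{eq:series}, $H_\mu(x|y)$ is the coefficient in $P_{\bw,w_\mu}$ of a monomial in the new variables.  After normalization, taking such a coefficient amounts to differentiating and setting the new variables to zero.  Since $x$ and $y$ are the inverses of the remaining variables, Theorem~\ref{thm:words} shows that $\Nop(H_\mu(x|y))$ is Lorentzian.

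By \eqref{eq:catalan}, $s^{(k)}_\mu-h_\mu$ is a $\Z[q]$-combination of the $h_\nu$ with $\nu$ strictly dominating $\mu$.  Hence the $H_\mu$ are unique and polynomial in $q$.  The cases $q=0$ and $q=1$ follow by taking limits.  For the last assertion, enlarge $k$ until $k\ge|\lambda|$.  Then $s^{(k)}_\mu=s_\mu$ for all $\mu$ that occur, and $H_\mu=s_\mu^\perp H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $H=s^{(k)}_\lambda$, all $f_i$ equal $k+1$, and \eqref{eq:coproduct} is \eqref{eq:skew}.  Apply Theorem~\ref{thm:catalan} with $y$ empty.
\end{proof}

We do not know whether all Catalan functions indexed by partitions have Lorentzian normalizations; our proof uses the monotonicity of the $f_i$.  This condition does hold for $\psi_i=i+1$.  That choice gives the modified Hall--Littlewood function $Q'_\lambda=\sum_\nu K_{\nu\lambda}(q)s_\nu$, and $Q'_{\lambda'}(\varnothing|x)$ is the $q$-Whittaker polynomial $P_\lambda(x;q,0)$; see Macdonald \cite[Chapters~III and~VI]{Macdonald}.

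\begin{corollary}\label{cor:HL}
For every partition $\lambda$, every $n\ge1$, and every real $q\ge0$, the normalizations of $Q'_\lambda(x_1,\ldots,x_n;q)$ and $P_\lambda(x_1,\ldots,x_n;q,0)$ are Lorentzian.
\end{corollary}

\begin{example}
The choice of basis in \eqref{eq:skew} matters.  We have $s^{(4)}_{(4,2)}=Q'_{(4,2)}=s_{(4,2)}+qs_{(5,1)}+q^2s_{(6)}$, and
\[
  s^{(4)}_{(4,2)/(2)}=h_2^2+qh_3h_1+q^2h_4
\]
has a Lorentzian normalization by Theorem~\ref{thm:main}.  If we expand in the basis $Q'_\mu(x')$ instead, the coefficient of $Q'_{(2)}(x')$ is $h_2^2+qh_4$.  Its coefficients at $x_1^4$, $x_1^3x_2$, $x_1^2x_2^2$, and $x_1^2x_2x_3$ are $1+q$, $2+q$, $3+q$, and $4+q$.  On the vectors $\mathbf e_1$ and $(\mathbf e_2+\cdots+\mathbf e_n)/(n-1)$, the Hessian of $\partial_{x_1}^2\Nop(h_2^2+qh_4)$ has determinant $q-(1+q)/(n-1)$.  So this normalization is not Lorentzian when $q>0$ and $n>2+1/q$.
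\end{example}

Butler \cite{Butler} proved that the numbers of subgroups of order $p^j$ in a finite abelian $p$-group are unimodal in $j$, even coefficientwise as polynomials in $p$.  For each prime $p$, we obtain log-concavity.

\begin{corollary}
Let $G$ be a finite abelian $p$-group, and let $c_\alpha$ count the chains of subgroups $0=G_0\subseteq\cdots\subseteq G_n=G$ with $|G_i/G_{i-1}|=p^{\alpha_i}$.  Then $\Nop(\sum_\alpha c_\alpha x^\alpha)$ is Lorentzian.  In particular, the numbers $b_j$ of subgroups of order $p^j$ satisfy $b_j^2\ge b_{j-1}b_{j+1}$.
\end{corollary}

\begin{proof}
If $G$ has type $\lambda$, then $\sum_\alpha c_\alpha x^\alpha=p^{\sum_i(i-1)\lambda_i}Q'_\lambda(x;1/p)$; see \cite{ButlerMemoir} or \cite[Chapter~III]{Macdonald}.  Apply Corollary~\ref{cor:HL}, and then \eqref{eq:logconcave} with $n=2$.
\end{proof}

\section{Affine Demazure characters}\label{sec:demazure}

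A Demazure operator involves the inverse of an element $T_a$.  The following choice of reduced word allows these inverses to be cancelled.  Letters are read modulo $N$.

\begin{lemma}\label{lem:goodword}
Every $w\in W$ has a reduced word in which any two occurrences of a letter $i$ are separated by an occurrence of $i-1$.
\end{lemma}

\begin{proof}
This is clear for $N=2$, so let $N\ge3$.  Choose a reduced word $i_1,\ldots,i_m$ that maximizes
\[
  \sum_{j=1}^m\bigl(i_j-s_{i_1}\cdots s_{i_{j-1}}(i_j)\bigr).
\]
This sum depends only on the letters modulo $N$.  It is unchanged by commutations, and it increases by one when $i,i+1,i$ is replaced by $i+1,i,i+1$.

Suppose that two occurrences of some letter $i$ have no $i-1$ between them, and choose such a pair at the smallest distance.  Then there is no $i$ between them.  There is an $i+1$ between them, since the word is reduced.  There is only one, since two would form a closer pair.  Commutations now produce the factor $i,i+1,i$, contrary to maximality.
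\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:demazure}]
By continuity, we may assume that $q>0$.  Work in setting (B), with $N=n$.  Let $m_0,\ldots,m_{N-1}\ge0$ be the values of $\Lambda$ on the simple coroots, and put $T^\Lambda=\prod_iT_i^{m_i}$.  Since $s_iT_i=T_i\xi_{i+1}/\xi_i$, the assignment
\[
  e^{\Lambda-\sum\beta_i\alpha_i}\longmapsto T^\Lambda\prod_{i=0}^{N-1}(\xi_{i+1}/\xi_i)^{\beta_i}
\]
is $W$-equivariant.  It carries the Demazure operator $(1-e^{-\alpha_i})^{-1}(1-e^{-\alpha_i}s_i)$ to
\[
  \pi_i=\partial_i\xi_i=T_{i-1}^{-1}\partial_iT_i.
\]
The Demazure character formula of Kumar and Mathieu \cite[Chapter~8]{Kumar} states that the character of $V_w(\Lambda)$ is obtained by applying these operators to $e^\Lambda$ along any reduced word for $w$.  Hence $\chi_{w,\Lambda}(z;q)=\eps\bigl(\pi_{i_1}\cdots\pi_{i_m}(T^\Lambda)\bigr)$.

Use the word from Lemma~\ref{lem:goodword}, with letters in $\{0,\ldots,N-1\}$.  Move each factor $T_{i-1}^{-1}$ to the left.  Either it reaches the left end, or it cancels the factor $T_{i-1}$ of the nearest preceding letter $i-1$.  By the lemma, no factor is needed twice.  For $i=0$, the cancellation leaves $T_{N-1}/T_{-1}=\xi_0\cdots\xi_{N-1}$, which is $W$-invariant and also moves to the left end.  What remains after these leftmost factors is an operator word $\bw$.  Applying $\bw$ to $1$ gives its coefficient of $\partial_{\mathrm{id}}$.  So $\chi_{w,\Lambda}(z;q)$ is a positive multiple of a Laurent monomial times $P_{\bw,\mathrm{id}}$.

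By Theorem~\ref{thm:words}, the desired conclusion holds for $\chi_{w,\Lambda}(x^{-1};q)$, for all $w$ and $\Lambda$.  Finally, let $*$ denote the diagram automorphism $i\mapsto-i$.  The definition gives
\[
  \chi_{w,\Lambda}(x_1,\ldots,x_n;q)=\chi_{w^*,\Lambda^*}(x_n^{-1},\ldots,x_1^{-1};q),
\]
and the theorem follows.
\end{proof}

\end{document}
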